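\documentclass{amsart}
\usepackage{amssymb,amsthm,enumerate,tikz,hyperref}
\usetikzlibrary{matrix}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\hdim}{\dim_{\mathrm H}}
\newcommand{\lhdim}{\dim_{\mathrm H}^{\mathrm{loc}}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title[Phonons of the pinned Frenkel--Kontorova chain]{On the phonon spectrum of the pinned Frenkel--Kontorova chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider small oscillations about incommensurate ground states of the Frenkel--Kontorova chain with coupling $k>2\sqrt{1+\pi^2}$. For every irrational mean spacing and every ground state, we prove that there are no localized phonons. For all $k\ge14$, and all smaller $k$ in this range outside a discrete set, the spectrum is a Cantor set of zero Lebesgue measure and is purely singular continuous. For noble spacings we compute its local Hausdorff dimension. At large coupling exactly one frequency is extended, and for noble spacings the spectrum then has dimension one. The proofs rest on an exact reduction of H\"older cocycles over Sturmian subshifts to two matrices, which makes the trace map available. This confirms, in the strongly pinned regime, the critical behavior seen in numerical studies.
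\end{abstract}

\maketitle

\section{Introduction}

The Frenkel--Kontorova chain, a row of atoms joined by springs and placed in a periodic substrate, is the basic model of an incommensurate crystal. Its ground states are described by Aubry--Mather theory \cite{ALD,Mat,Ban}. When the substrate is weak and the mean spacing is Diophantine, they lie on an invariant circle of the standard map and the chain slides freely. When the substrate is strong, they lie on an invariant Cantor set, a \emph{cantorus}, and the chain is pinned. The small oscillations, or phonons, are governed by a discrete Schr\"odinger operator whose potential is produced by the ground state itself. The analogy between pinning and Anderson localization goes back to Aubry and Andr\'e \cite{AA}, and it raises the question of whether the phonons of a pinned chain are localized.

This question has been studied numerically since the 1990s. Burkov, Koltenbah and Bruch \cite{BKB} computed participation ratios. Ketoja and Satija \cite{KS1} found by decimation that the lowest mode is \emph{critical}, meaning neither extended nor localized, throughout the pinned phase. Tong, Li and Hu \cite{TLH} reached the same conclusion for all modes; see also \cite{ZCS}. On the rigorous side, Avila, Khanin and Leguil \cite{AKL} proved that the operator has an absolutely continuous component when the ground state lies on an analytic invariant circle. We know of no theorem that determines the spectral type in the pinned phase.

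Critical behavior is well understood for Sturmian potentials with finitely many values \cite{Sut,BIST,DKL,DL4}. There the transfer matrices are words in two fixed matrices, and their traces obey a polynomial recursion, the trace map. The phonon potential takes infinitely many values, and its value at a site depends on the whole configuration. For such potentials the available result is that of Damanik and Lenz \cite{DL3}, who obtain zero-measure spectrum for a \emph{generic} continuous function on a Boshernitzan subshift. That result gives no information about a prescribed function.

Our approach comes from Yessen's work on the quantum Ising quasicrystal \cite{Yes}, developed further in \cite{DMY}. The idea is to let the spectral parameter trace out a curve that \emph{crosses} the invariant surfaces of the trace map. The spectrum is where this curve meets the set of bounded forward orbits, and its local dimension is determined by the surface being crossed. In \cite{Yes} the curve is an explicit line. We show that the pinned chain also has such a curve. It is defined only near the spectrum, by a convergent infinite product. Informally, the outcome is this: \emph{the phonons of a strongly pinned chain are never localized, and their spectrum is a Cantor set of measure zero whose local scaling is governed by one analytic function of the frequency.} The same function detects an exceptional extended mode at large coupling. That mode comes from the dimer structure of the chain, whose relevance was noticed by Ketoja and Satija \cite{KS2}.

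Several tools are borrowed. The matrices $S$ and $U$ of Section \ref{sec:red} are stable and unstable holonomies in the sense of \cite{BGV}. The vanishing of the Lyapunov exponent follows the strategy of \cite{DL2}. The treatment of traces and squares follows \cite{Sut,BIST,DKL,DL4}, and the confinement of atoms to the wells is Goroff's argument \cite{Gor}. The new steps are the reduction to two matrices (Proposition \ref{p:red}), the proof that the resulting invariant does not vanish identically, and its computation for the chain.

\section{The incommensurate Frenkel--Kontorova chain}

\subsection{The model}

For $k>0$, the formal energy of a configuration $x\in\R^\Z$ is
\[
\sum_n \Big(\tfrac12(x_{n+1}-x_n)^2+\frac{k}{4\pi^2}(1-\cos2\pi x_n)\Big).
\]
A configuration is \emph{minimizing} if no change of finitely many coordinates lowers the energy. In that case
\begin{equation}\label{e:eq}
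x_{n+1}-2x_n+x_{n-1}=\frac{k}{2\pi}\sin2\pi x_n .
\end{equation}
A \emph{ground state} is a recurrent minimizing configuration. We fix an irrational mean spacing $\alpha=\lim x_n/n$. Adding an integer multiple of $n$ to $x_n$ does not affect what follows, so we take $\alpha\in(0,1)$.

By \cite{ALD,Mat,Ban}, there is a strictly increasing function $h$ with $h(\theta+1)=h(\theta)+1$ such that the ground states are exactly the sequences $h^\pm(\theta+n\alpha)$, $\theta\in\R$. Here $h^+$ and $h^-$ are the right and left limits of $h$. The \emph{phonon operator} is the second variation of the energy,
\begin{equation}\label{e:H}
(H\psi)_n=-\psi_{n+1}-\psi_{n-1}+(2+k\cos2\pi x_n)\psi_n,\qquad \psi\in\ell^2(\Z).
\end{equation}
Its spectral parameter $E$ is the squared frequency.

\subsection{Sturmian representation}

Define sequences in $\{0,1\}^\Z$ by
\[
\theta^+_n=\lfloor\theta+(n+1)\alpha\rfloor-\lfloor\theta+n\alpha\rfloor,\qquad
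\theta^-_n=\lceil\theta+(n+1)\alpha\rceil-\lceil\theta+n\alpha\rceil .
\]
The Sturmian subshift $\Omega$ consists of the $\theta^+$ with $\theta\in[0,1)$ and the $\theta^-$ with $\theta\in(0,1]$. The shift $T$ acts on it by $\theta\mapsto\theta+\alpha \bmod 1$. It is minimal, with a unique invariant probability measure $\mu$. We order $\Omega$ by $\theta$, putting $\theta^-<\theta^+$ when the two differ.

The least element $\omega^+=0^+$ and the greatest element $\omega^-=1^-$ differ at exactly two sites:
\[
(\omega^+_{-1},\omega^+_0)=(1,0),\qquad(\omega^-_{-1},\omega^-_0)=(0,1).
\]
For $j\neq0$, the points $T^j\omega^-<T^j\omega^+$ are adjacent in the order. An \emph{$N$-cylinder} is a class of sequences that agree on $[-N,N-1]$. The $N$-cylinders are the $2N+1$ order intervals obtained by cutting $\Omega$ between $T^j\omega^-$ and $T^j\omega^+$ for $0<|j|\le N$. The sets $\{\omega_0=0\}$ and $\{\omega_0=1\}$ are the two intervals produced by the cut $j=-1$.

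For $\kappa>0$, a function on $\Omega$ is \emph{$\kappa$-H\"older} if its oscillation on $N$-cylinders is $O(e^{-\kappa N})$.

\begin{lem}\label{l:jump}
Let $F$ be $\kappa$-H\"older, and suppose that $F(T^j\omega^+)=F(T^j\omega^-)$ for all $j\ne0,-1$. Then $F(\omega)$ depends only on $\omega_0$. If the equality also holds for $j=-1$, then $F$ is constant.
\end{lem}

\begin{proof}
Each of the intervals in question is a union of at most $2N+1$ consecutive $N$-cylinders, and $F$ takes equal values at the facing endpoints of neighboring cylinders. Its oscillation on the interval is therefore $O(Ne^{-\kappa N})$ for every $N$.
\end{proof}

We shall use the discrete maximum principle in the following form. Suppose that $u_{n+1}+u_{n-1}=c_nu_n$ with complex $|c_n|\ge2\cosh\kappa$. If this holds for $|n|<N$, or if $u$ is bounded and it holds for $n\ge1$, then respectively
\begin{equation}\label{e:max}
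|u_0|\le2e^{-\kappa N}\max(|u_N|,|u_{-N}|),\qquad |u_n|\le e^{-\kappa n}|u_0|\quad(n\ge0).
\end{equation}
Both follow by comparing $|u_n|$ with combinations of $e^{\pm\kappa n}$.

Put $k_G=2\sqrt{1+\pi^2}\approx6.6$. For $k>k_G$, define $\nu>2$, $\kappa>0$ and $r\in(0,\frac14)$ by
\begin{equation}\label{e:par}
\nu=\sqrt{k^2-4\pi^2},\qquad2\cosh\kappa=2+\nu,\qquad \sin2\pi r=2\pi/k .
\end{equation}

\begin{lem}\label{l:code}
Let $k>k_G$. For each $\omega\in\Omega$ the equation
\begin{equation}\label{e:xi}
\xi_{n+1}-2\xi_n+\xi_{n-1}+\omega_n-\omega_{n-1}=\frac k{2\pi}\sin2\pi\xi_n
\end{equation}
has a unique solution with values in $(-r,r)$. It has the form $\xi_n=\xi(T^n\omega)$, with $\xi$ a $\kappa$-H\"older function. The potentials in \eqref{e:H} are exactly the sequences $f(T^n\omega)$, where $f=2+k\cos2\pi\xi$. The function $f$ is nonconstant and $\kappa$-H\"older, with values in $[2+\nu,2+k]$.
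\end{lem}

\begin{proof}
A ground state satisfies $0<x_{n+1}-x_n<1$. Thus \eqref{e:eq} gives $|\sin2\pi x_n|<2\pi/k$, that is, $|k\cos2\pi x_n|>\nu>2$. Minimality in the single variable $x_n$ gives $2+k\cos2\pi x_n\ge0$. Hence $x_n\in\Z+(-r,r)$.

After translating $\theta$, we may therefore assume that $h^+(\theta)$ lies within $r$ of $\lfloor\theta\rfloor$, and $h^-(\theta)$ within $r$ of $\lceil\theta\rceil-1$. The ground state $h^\pm(\theta+n\alpha)$ then has the form $p_n+\xi_n$, with $p_n\in\Z$, $p_{n+1}-p_n=\theta^\pm_n$ and $|\xi_n|<r$. Equation \eqref{e:eq} becomes \eqref{e:xi}.

Take two solutions of \eqref{e:xi} in $(-r,r)$, for sequences in the same $N$-cylinder. For $|n|<N$ their difference satisfies $u_{n+1}+u_{n-1}=c_nu_n$, where $c_n-2$ is an average of $k\cos2\pi x$ over a subinterval of $(-r,r)$. So $c_n\ge2+\nu$, and \eqref{e:max} gives both uniqueness and the H\"older bound. Since $h$ is strictly increasing, $\xi$ takes infinitely many values, and so does $f$.
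\end{proof}

\subsection{The problem and main results}

For any real $\kappa$-H\"older function $f$ on $\Omega$, let
\[
(H_\omega\psi)_n=-\psi_{n+1}-\psi_{n-1}+f(T^n\omega)\psi_n,\qquad
M(\omega)=\begin{pmatrix}f(\omega)-E&-1\\1&0\end{pmatrix}.
\]
Let $M_n(\omega)$, $n\in\Z$, be the cocycle generated by $M$. It sends $(\psi_0,\psi_{-1})$ to $(\psi_n,\psi_{n-1})$ for every solution of $H_\omega\psi=E\psi$. The Lyapunov exponent is
\[
L(E)=\lim_{n\to\infty}\frac1n\int\log\|M_n\|\,d\mu,\qquad E\in\C.
\]
The spectrum $\Sigma$ of $H_\omega$ does not depend on $\omega$ and has no isolated points. We write $\conv\Sigma$ for its convex hull, and
\[
\lhdim(\Sigma,E)=\lim_{\varepsilon\downarrow0}\hdim\big(\Sigma\cap(E-\varepsilon,E+\varepsilon)\big).
\]

The number $\alpha=[0;a_1,a_2,\dots]$ is \emph{noble} if $a_n=1$ for all large $n$, as for the golden mean. We denote by $D:[0,\infty)\to(0,1]$ the dimension function of the Fibonacci trace map, recalled in Section \ref{sec:fib}. It is continuous, $D(0)=1$, and $D(V)<1$ for $V>0$.

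\begin{thm}\label{t:A}
Let $\alpha\in(0,1)$ be irrational and $k>k_G$. The following statements hold for the phonon operator $H$ of every ground state with mean spacing $\alpha$.
\begin{enumerate}[i.]
\item $\Sigma=\{E:L(E)=0\}$. For $E\in\Sigma$, no nonzero solution of $H\psi=E\psi$ tends to zero at $+\infty$. In particular, $H$ has no eigenvalues.
\item There is a set $\mathcal K_\alpha\subset(k_G,14)$, with no accumulation point other than possibly $k_G$, such that for $k\notin\mathcal K_\alpha$ the set $\Sigma$ is a Cantor set of zero Lebesgue measure and $H$ is purely singular continuous. For these $k$ and all but finitely many $E\in\Sigma$, some solution is unbounded.
\item If $k\notin\mathcal K_\alpha$ and $\alpha$ is noble, then $\lhdim(\Sigma,E)=D(I(E))$ for all $E\in\Sigma$, where $I$ is real analytic near $\Sigma$ and nonnegative on $\Sigma$. In particular, the local dimension is positive and continuous.
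\item There is an absolute constant $k_0$ such that for $k\ge k_0$ there is exactly one $E_*\in\Sigma$ at which all solutions are bounded, and $E_*=k+2+O(1/k)$. If $\alpha$ is noble, the local dimension equals one at $E_*$ and is less than one at every other point of $\Sigma$. In particular, $\hdim\Sigma=1$.
\end{enumerate}
\end{thm}

We derive this from a theorem on arbitrary H\"older potentials.

\begin{thm}\label{t:B}
Let $\alpha$ be irrational and let $f:\Omega\to\R$ be $\kappa$-H\"older. There is a holomorphic function $I$ on the open set $\U=\{E\in\C:2L(E)<\kappa\}$, real on $\U\cap\R$, with the following properties.
\begin{enumerate}[i.]
\item $\Sigma=\{L=0\}\subset\U$. For $E\in\Sigma$ and $\omega\in\Omega$, we have $I(E)\ge0$, and no nonzero solution of $H_\omega\psi=E\psi$ tends to zero at $+\infty$. If $I(E)>0$, some solution is unbounded.
\item Suppose that $I$ has finitely many zeros in $\Sigma$. Then $\Sigma$ is a Cantor set of zero Lebesgue measure, and every $H_\omega$ is purely singular continuous. If $\alpha$ is noble, then $\lhdim(\Sigma,E)=D(I(E))$ on $\Sigma$.
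\item The hypothesis of (ii) holds if $f$ is nonconstant and $\conv\Sigma\subset\U$. This inclusion holds whenever
\begin{equation}\label{e:bunch}
(2+\osc f)^2+2<2\cosh\kappa,\qquad \osc f=\max f-\min f.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
Theorem \ref{t:B} also covers Sturmian chains of atoms with Gaussian tails. More generally, let $f(\omega)=\sum_mg(m)\omega_m$, where $g\not\equiv0$ is real and decays faster than every exponential. Then \eqref{e:bunch} holds with $\kappa$ large. Also $f$ is nonconstant, since $f(T^n\omega^+)-f(T^n\omega^-)=g(-n-1)-g(-n)$.
\end{rem}

Theorem \ref{t:A} does not cover the whole pinned phase. For the golden mean, pinning is observed numerically from $k\approx0.97$ on. For $k\le k_G$ we have not established the H\"older coding of Lemma \ref{l:code}, although Theorem \ref{t:B} applies wherever that coding holds. We also do not know whether the exceptional couplings really occur.

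\begin{conj}
The set $\mathcal K_\alpha$ is empty for every irrational $\alpha$.
\end{conj}

\section{Hierarchy of results}

The diagram shows the main dependencies (\textbf{T}, \textbf{P} and \textbf{L} denote theorems, propositions and lemmas). The published results that we use without proof are Theorem \ref{t:dmy} and facts (F1)--(F5) of Appendix \ref{app}.

\begin{center}
\begin{tikzpicture}
\matrix(m)[matrix of nodes,row sep=1.4em,column sep=1.4em]{
 & & \textbf{T} \ref{t:A} & & \\
\textbf{L} \ref{l:code} & & \textbf{T} \ref{t:B} & & \textbf{L} \ref{l:k}, \ref{l:phi}\\
\textbf{P} \ref{p:L} & \textbf{P} \ref{p:red} & \textbf{L} \ref{l:trace}, \ref{l:pos} & \textbf{L} \ref{l:sq} & \textbf{T} \ref{t:dmy}\\
 & \textbf{L} \ref{l:jump} & & & \\};
\path[-stealth] (m-2-1) edge (m-1-3) (m-2-3) edge (m-1-3) (m-2-5) edge (m-1-3)
(m-3-1) edge (m-2-3) (m-3-2) edge (m-2-3) (m-3-3) edge (m-2-3)
(m-3-4) edge (m-2-3) (m-3-5) edge (m-2-3) (m-4-2) edge (m-3-2);
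\end{tikzpicture}
\end{center}

\section{Dynamics of transfer matrices and their traces}

Throughout this section $f$ is an arbitrary real $\kappa$-H\"older function.

\subsection{The Lyapunov exponent on the spectrum}

\begin{prop}\label{p:L}
$\Sigma=\{E:L(E)=0\}$.
\end{prop}

\begin{proof}
By (F2), $L>0$ off $\Sigma$. Let $E\in\Sigma$. By (F2) again, there are $\omega\in\Omega$, a real unit vector $v$ and a constant $C_0$ with $\|M_n(\omega)v\|\le C_0$ for all $n\in\Z$. Fix $\varepsilon>0$. By (F1), $\sup_\Omega\|M_\ell\|\le e^{(L+\varepsilon)\ell}$ for all large $\ell$.

Let $X=M_\ell(\omega)$ and $Y=M_\ell(T^{-\ell}\omega)$, and let $v^\perp$ be a unit vector orthogonal to $v$. Since $\det Y=1$, we have $\|Y^{t}v^\perp\|=\|Y^{-1}v\|\le C_0$. The identity $XY=(Xv)(Y^tv)^t+(Xv^\perp)(Y^tv^\perp)^t$ then gives
\[
\|M_{2\ell}(T^{-\ell}\omega)\|\le2C_0e^{(L+\varepsilon)\ell}.
\]
Put $R=\sup\|M\|$, and fix an integer $K\ge2$ with $\kappa(K-1)>2\log R$. Note that $K$ does not depend on $\varepsilon$. If $\omega'$ lies in the $N$-cylinder of $\omega$ and $N\ge K\ell$, telescoping shows that $M_{2\ell}(T^{-\ell}\omega')$ differs from $M_{2\ell}(T^{-\ell}\omega)$ by $O(\ell R^{2\ell}e^{-\kappa(K-1)\ell})$. So for large $\ell$,
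\begin{equation}\label{e:drop}
\|M_{2\ell}(T^{-\ell}\omega')\|\le(2C_0+1)e^{(L+\varepsilon)\ell}.
\end{equation}

Let $q$ be a large continued fraction denominator of $\alpha$. Then
\[
\eta=\min_{0<j<q}\operatorname{dist}(j\alpha,\Z)
\]
satisfies $1/(2q)<\eta<1/q$. Take $N=\lfloor(q-1)/2\rfloor$ and $\ell=\lfloor N/K\rfloor$. The points $j\alpha$, $|j|\le N$, are $\eta$-separated on the circle. Hence the $N$-cylinder of $\omega$ contains an open arc of length $\eta$. An orbit visits this arc with frequency $\eta$, and consecutive visits are at least $q\ge3\ell$ steps apart.

Cut a $\mu$-typical orbit into blocks of length $2\ell$ centered at the visits, and the blocks between them, which have length at least $\ell$. Apply \eqref{e:drop} to the former and (F1) to the latter. This gives
\[
L\le L+\varepsilon-\eta\big((L+\varepsilon)\ell-\log(2C_0+1)\big).
\]
As $q\to\infty$, we have $\eta\to0$ and $\liminf\eta\ell\ge1/(4K)$. Thus $L\le(1-\frac1{4K})(L+\varepsilon)$. Letting $\varepsilon\to0$ gives $L=0$.
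\end{proof}

\subsection{Reduction to two matrices}\label{sec:red}

Let $E_0\in\U$ and $L(E_0)<\beta<\kappa/2$. By (F1), $\sup_\Omega\|M_m\|<e^{\beta m}$ for some $m\ge1$. This inequality survives small changes of $E$ and small uniform changes of $f$, even complex ones. By submultiplicativity, $\U$ is open and
\begin{equation}\label{e:growth}
\|M_n(\omega)\|\le Ce^{\beta|n|}\qquad(n\in\Z,\ \omega\in\Omega)
\end{equation}
holds uniformly near $E_0$. All estimates in this subsection are locally uniform in $E\in\U$.

Set
\[
\delta_n=f(T^n\omega^+)-f(T^n\omega^-)=O(e^{-\kappa|n|}),\qquad G_n=M_n(\omega^+)^{-1}M_n(\omega^-).
\]
With $\Pi=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, direct multiplication gives
\begin{equation}\label{e:series}
G_{n+1}-G_n=\delta_n\,M_n(\omega^+)^{-1}\,\Pi\,M_n(\omega^-).
\end{equation}
By \eqref{e:growth} these differences are summable. We may therefore define
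\begin{equation}\label{e:I}
S=\lim_{n\to+\infty}G_n,\quad U=\lim_{n\to-\infty}G_n,\quad \Lambda=SU^{-1},\quad I=\tfrac14(\tr\Lambda-2).
\end{equation}
All four are holomorphic on $\U$ and real for real $E$.

\begin{prop}\label{p:red}
For $E\in\U$ there are $A_0,A_1\in\mathrm{SL}(2,\C)$ and a $\kappa$-H\"older map $P:\Omega\to\mathrm{SL}(2,\C)$ such that $P(\omega^+)=\Id$ and
\[
M(\omega)=P(T\omega)\,A_{\omega_0}\,P(\omega)^{-1}\qquad(\omega\in\Omega).
\]
They are holomorphic in $E$ and real for real $E$. Moreover, $\Lambda=A_0^{-1}A_1A_0A_1^{-1}$.
\end{prop}

\begin{proof}
Define
\[
Q_j=M_j(\omega^+)\,S\,M_j(\omega^-)^{-1}\quad(j\ge1),\qquad
Q_j=M_j(\omega^+)\,U\,M_j(\omega^-)^{-1}\quad(j\le-1).
\]
Then
\begin{equation}\label{e:equiv}
Q_{j+1}M(T^j\omega^-)=M(T^j\omega^+)Q_j\qquad(j\ne0,-1).
\end{equation}
For $j\ge1$, summing \eqref{e:series} from $j$ onward gives
\begin{equation}\label{e:Q}
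Q_j=\Id+\sum_{n\ge0}\delta_{j+n}M_n(T^j\omega^+)^{-1}\,\Pi\,M_n(T^j\omega^-).
\end{equation}
For $j\le-1$ the same formula holds with $-\sum_{n<0}$ in place of $\sum_{n\ge0}$. Hence $Q_j=\Id+O(e^{-\kappa|j|})$.

We now build a function whose jumps are the $Q_j$. Let $P_N(\omega)$ be the product of those $Q_j$, $0<|j|\le N$, for which $T^j\omega^+\le\omega$. The factors are arranged by the order of $\Omega$, with larger points $T^j\omega^+$ further to the left. The empty product is $\Id$.

Each $P_N$ is constant on $N$-cylinders. All these products are bounded by $\prod_j\|Q_j\|<\infty$, and $P_{N+1}$ arises from $P_N$ by inserting at most two factors $\Id+O(e^{-\kappa N})$. So $P_N$ converges uniformly to a $\kappa$-H\"older map $P$, holomorphic in $E$. By construction $P(\omega^+)=\Id$. Since $T^j\omega^-$ is the immediate predecessor of $T^j\omega^+$,
\begin{equation}\label{e:Pjump}
P(T^j\omega^+)=Q_jP(T^j\omega^-)\qquad(j\neq0).
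\end{equation}

The map $\widetilde M(\omega)=P(T\omega)^{-1}M(\omega)P(\omega)$ is $\kappa$-H\"older. By \eqref{e:equiv} and \eqref{e:Pjump}, it takes equal values at $T^j\omega^+$ and $T^j\omega^-$ for $j\neq0,-1$. By Lemma \ref{l:jump}, it has the form $A_{\omega_0}$. Evaluating it at $\omega^\pm$ and $T^{-1}\omega^\pm$, we find
\begin{align*}
A_0^{-1}A_1&=M(\omega^+)^{-1}Q_1M(\omega^-)P(\omega^-)=SP(\omega^-),\\
A_1A_0^{-1}&=M(T^{-1}\omega^+)Q_{-1}M(T^{-1}\omega^-)^{-1}P(\omega^-)=UP(\omega^-).
\end{align*}
The formula for $\Lambda$ follows.
\end{proof}

\subsection{Bounded traces}

For a word $w=w_1\cdots w_m$, put $A_w=A_{w_m}\cdots A_{w_1}$. The standard words of $\alpha$ are
\[
s_{-1}=1,\qquad s_0=0,\qquad s_1=s_0^{a_1-1}s_{-1},\qquad s_{n+1}=s_n^{a_{n+1}}s_{n-1}\quad(n\geq1).
\]
Starting from $\{s_0,s_{-1}\}$, they are generated by a chain of pairs of words. At each step one word of the pair is discarded and replaced by the concatenation of the two. For $n\ge1$ the chain passes through $\{s_n,s_n^js_{n-1}\}$, $0\le j\le a_{n+1}$.

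Given a pair in the chain, let $x,y$ be the traces of its two matrices, and $z$ the trace of their product. By Cayley--Hamilton, $z'=xy-z$ is the trace belonging to the word just discarded. Fricke's formula for the trace of a commutator gives
\begin{equation}\label{e:fricke}
x^2+y^2+z^2-xyz=4+4I(E)
\end{equation}
for the first pair. The left side is unchanged along the chain, so \eqref{e:fricke} holds for every pair.

\begin{lem}\label{l:trace}
If $E\in\Sigma$, the sequences $\tr A_{s_n}$ and $\tr A_{s_{n+1}s_n}$ are bounded.
\end{lem}

\begin{proof}
Call a pair \emph{escaping} if $|x|,|y|>2$ and $|z|\ge|z'|$. For such a pair,
\[
|z|\ge|xy|/2>\max(|x|,|y|).
\]
Suppose that $y$ is discarded next. The new pair has traces $x,z$, and its product has trace $xz-y$, of modulus at least $|y|$. So it is escaping as well. From then on, $\log|\frac12\tr A_w|$ is positive and superadditive along the chain. Hence $|\tr A_{s_n}|\ge e^{c|s_n|}$ for some $c>0$ and all large $n$. Since $s_n$ occurs in $\Omega$ and $P$ is bounded, this contradicts (F1) and $L(E)=0$. Thus no pair is escaping.

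Call a word \emph{small} if its trace has modulus at most $2$. If a pair contains a small word, so does the next pair. Otherwise the next pair would have $|x|,|y|>2\ge|z'|$, hence $|z|>2$, and it would be escaping.

Suppose that some pair contains a small word. For large $n$, both $\{s_n,s_{n-1}\}$ and $\{s_n,s_ns_{n-1}\}$ then contain one. So either $s_n$ is small, or both $s_{n-1}$ and $s_ns_{n-1}$ are. By \eqref{e:fricke}, $\tr A_{s_n}$ is bounded. A second use of \eqref{e:fricke} bounds $\tr A_{s_{n+1}s_n}$.

If no pair contains a small word, then $|z|<|z'|$ at every step. In this case $|x|+|y|+|z|$ decreases along the chain, and the conclusion again follows.
\end{proof}

\begin{lem}\label{l:pos}
If $E\in\Sigma$, then $I(E)\ge0$.
\end{lem}

\begin{proof}
Suppose that $\tr\Lambda<2$. A computation in normal form shows that a commutator in $\mathrm{SL}(2,\R)$ has trace at least $2$ if one of the two matrices is elliptic, parabolic or $\pm\Id$. So, after a real conjugation, $A_0=\pm\operatorname{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$. Write $A_1=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Then $\tr\Lambda-2=-(\lambda-\lambda^{-1})^2bc$, so $bc>0$ and $ad=1+bc>0$.

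After changing the signs of the $A_i$ and conjugating by $\operatorname{diag}(1,-1)$ if necessary, both matrices are nonnegative and $A_1$ is positive. The product of the two coordinates of a positive vector is preserved by $A_0$. It is multiplied by at least $ad+bc>1$ by $A_1$. The letter $1$ has frequency $\alpha>0$, so $L(E)>0$. This contradicts Proposition \ref{p:L}.
\end{proof}

The next lemma is essentially contained in \cite{DKL}. We include the short proof.

\begin{lem}\label{l:sq}
Let $E\in\U$, and suppose that the two sequences in Lemma \ref{l:trace} are bounded. Then for every $\omega\in\Omega$ and $v\ne0$, the vector $M_n(\omega)v$ does not tend to zero as $n\to+\infty$.
\end{lem}

\begin{proof}
We claim that $\omega_0\omega_1\cdots$ begins with arbitrarily long squares $ww$, where $w$ is a cyclic permutation of some $s_n$ or $s_{n+1}s_n$. We use the partitions of (F5).

Suppose that at a large level $n$, site $0$ lies in a long block followed by another long block. These are followed by $s_n$ or by $s_{n-1}s_n$, and the latter also begins with $s_n$. So site $0$ lies in the first third of an occurrence of $s_n^3$, which gives a square of period $|s_n|$. If site $0$ lies in a short block at level $n$, then we are in the case just treated at level $n-1$.

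It remains to consider the case where, at every large level, site $0$ lies in a long block followed by a short one. Use this at levels $n+1$ and $n+2$. Starting with the level-$(n+1)$ block that contains site $0$, the sequence reads
\[
s_{n+1}\,s_n\,s_{n+1}\,s_{n+2}.
\]
The word $s_{n+2}$ begins with $s_{n+1}s_n$, which agrees with $s_ns_{n+1}$ except in the last two letters. So the sequence begins with $(s_{n+1}s_n)^2s_{n+1}$, except possibly for the last two letters. At level $n$, site $0$ precedes a short block, so it is not among the last two letters of its block $s_{n+1}$. A square of period $|s_{n+1}s_n|$ therefore starts at $0$. This proves the claim.

For these words $\tr A_w$ is bounded. With $v'=P(\omega)^{-1}v$, Cayley--Hamilton gives
\[
\|v'\|\le\|A_w^2v'\|+|\tr A_w|\,\|A_wv'\|.
\]
Since $P^{-1}$ is bounded, $M_{|w|}(\omega)v$ and $M_{2|w|}(\omega)v$ cannot both tend to zero.
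\end{proof}

\subsection{The Fibonacci trace map}\label{sec:fib}

The map $\Phi(x,y,z)=(2xy-z,x,y)$ preserves the Fricke--Vogt invariant
\[
\mathcal I(x,y,z)=x^2+y^2+z^2-2xyz-1.
\]
For $V>0$, the points of $\{\mathcal I=V\}$ with bounded full orbit form a hyperbolic Cantor set \cite{Can}. Let $D(V)$ be half of its Hausdorff dimension, and put $D(0)=1$. The function $D$ is analytic on $(0,\infty)$, with values in $(0,1)$ there \cite{Can}, and it is continuous at $0$ \cite{DG}.

The following is the general form of the local dimension formula of \cite{Yes}. It is given by \cite[Lemma 2.9 and Theorem 2.13]{DMY}; see also its use in \cite[Section 4]{FL}.

\begin{thm}\label{t:dmy}
Let $\gamma$ be a regular real analytic embedding of a compact interval into $\{\mathcal I>0\}$. Suppose that the set $B$ of parameters $t$ for which $\gamma(t)$ has bounded forward $\Phi$-orbit is a Cantor set. Then $\lhdim(B,t)=D(\mathcal I(\gamma(t)))$ for all $t\in B$.
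\end{thm}

\section{Proof of main results}

\subsection{Comparison with finitely valued potentials}

If $f$ takes finitely many values and the potentials are aperiodic, Kotani's theorem \cite{Kot} shows at once that $\{L=0\}$ has measure zero. That theorem does not apply here. Nor are $A_0$ and $A_1$ Schr\"odinger matrices, so we have no formula for $I$ from which to read off that it is nonzero. We show instead that $I$ vanishes at almost every point of $\Sigma$. We then exclude $I\equiv0$ by Liouville's theorem.

For $E\notin\conv\Sigma$, let $u^\pm$ be the solutions of $H_\omega u=Eu$ that decay at $\pm\infty$, and put
\[
m_+(\omega)=u^+_0/u^+_{-1},\qquad m_-(\omega)=u^-_{-1}/u^-_0 .
\]
These are the Green functions at the end site for the restrictions of $H_\omega$ to $[0,\infty)$ and $(-\infty,-1]$. Both restrictions have spectrum in $\conv\Sigma$, so $m_\pm$ are holomorphic and nonzero off that interval. Let $e_+(\omega)$ and $e_-(\omega)$ be the lines spanned by $(m_+,1)$ and $(1,m_-)$. Since $M_j(\omega^+)S=Q_jM_j(\omega^-)$ for $j\ge1$, with $Q_j$ bounded, and similarly for $U$, we have
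\begin{equation}\label{e:lines}
Se_+(\omega^-)=e_+(\omega^+),\qquad Ue_-(\omega^-)=e_-(\omega^+)\qquad(E\in\U\setminus\conv\Sigma).
\end{equation}

\subsection{Proof of Theorem \ref{t:B}-(i)}

Define $I$ by \eqref{e:I}. All statements but the last follow from Proposition \ref{p:L} and Lemmas \ref{l:trace}--\ref{l:sq}.

Suppose that $E\in\Sigma$ and that all solutions are bounded for some $\omega$. By (F4), there is a continuous $R:\Omega\to\mathrm{SL}(2,\R)$ with $R(T\omega)^{-1}M(\omega)R(\omega)\in\mathrm{SO}(2)$ for all $\omega$. As $n\to\pm\infty$, we have $R(T^n\omega^+)^{-1}R(T^n\omega^-)\to\Id$. Therefore both $S$ and $U$ lie in $R(\omega^+)\,\mathrm{SO}(2)\,R(\omega^-)^{-1}$. So $\Lambda$ is conjugate to a rotation, and $I(E)\le0$. \qed

\subsection{Proof of Theorem \ref{t:B}-(ii)}

By Proposition \ref{p:L} and (F3), the following holds for almost every $E\in\Sigma$ and both $\omega=\omega^\pm$. The boundary values of $e_+(\omega)$ and $e_-(\omega)$ at $E+i0$ are nonreal and complex conjugate to each other.

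Take boundary values in \eqref{e:lines}, and conjugate the second equation. Since $U$ is real, both $S$ and $U$ send $e_+(\omega^-)$ to $e_+(\omega^+)$. The real matrix $\Lambda$ thus preserves a nonreal line, so $|\tr\Lambda|\le2$. By Lemma \ref{l:pos}, $I(E)=0$.

Hence $I$ vanishes almost everywhere on $\Sigma$. Under the hypothesis of (ii), $\Sigma$ must have measure zero. Being compact and perfect, it is a Cantor set. There is no absolutely continuous spectrum, and by (i) there is no point spectrum.

Now let $a_n=1$ for $n>n_0$, where $n_0\ge2$. Put $\tau_n=\frac12\tr A_{s_n}$, and define the curve of initial conditions
\[
\gamma(E)=(\tau_{n_0+1},\tau_{n_0},\tau_{n_0-1}),\qquad E\in\U\cap\R .
\]
It is real analytic, and $\mathcal I(\gamma(E))=I(E)$ by \eqref{e:fricke}. For $n>n_0$ we have $s_{n+1}=s_ns_{n-1}$ and $\tau_{n+1}=2\tau_n\tau_{n-1}-\tau_{n-2}$. So the forward $\Phi$-orbit of $\gamma(E)$ lists the $\tau_n$.

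If $E\in\Sigma$, this orbit is bounded by Lemma \ref{l:trace}. If $E\notin\Sigma$, there is a solution that decays at $+\infty$, so the orbit is unbounded by Lemma \ref{l:sq}. Thus
\[
\Sigma=\{E\in\U\cap\R:\ \gamma(E)\text{ has bounded forward orbit}\}.
\]
Since $\Sigma$ contains no interval, $\gamma$ is not constant near any point of $\Sigma$. So all but finitely many $E\in\Sigma$ satisfy $\gamma'(E)\neq0$ and $I(E)>0$. At such a point, apply Theorem \ref{t:dmy} on a small interval with endpoints outside $\Sigma$. This gives $\lhdim(\Sigma,E)=D(I(E))$.

By countable stability of Hausdorff dimension, for each open interval $J$ that meets $\Sigma$, the number $\hdim(\Sigma\cap J)$ is the supremum of $D\circ I$ over the nonexceptional points of $\Sigma\cap J$. As $\Sigma$ is perfect and $D\circ I$ is continuous, the formula extends to the exceptional points. \qed

\subsection{Proof of Theorem \ref{t:B}-(iii)}

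On $\conv\Sigma\subset[\min f-2,\max f+2]$ we have $|f-E|\le2+\osc f$. Also $\|M\|^2+\|M\|^{-2}=(f-E)^2+2$ for real $E$. So \eqref{e:bunch} gives $\sup\|M\|^2<e^\kappa$ on $\conv\Sigma$, and hence $\conv\Sigma\subset\U$.

Assume this inclusion, and let $\U_0$ be the component of $\U$ that contains $\conv\Sigma$. If $I$ has infinitely many zeros in $\Sigma$, then $I\equiv0$ on $\U_0$. We show that $f$ is then constant.

\smallskip
\emph{Step 1: $\Lambda\equiv\Id$ on $\U_0$.} Suppose not. Then there is a disc $\Delta\subset\U_0$, centered at a point of $\Sigma$, on which $\Lambda-\Id$ is nilpotent and nowhere zero. Its kernel $e(E)$ depends holomorphically on $E\in\Delta$ and is real for real $E$.

Two matrices in $\mathrm{SL}(2,\C)$ whose commutator has trace $2$ share an eigenline, and the commutator is the identity on that line. So $e(E)$ is a common eigenline of $A_0$ and $A_1$, with eigenvalues $\lambda_0,\lambda_1$, say. Since $P(\omega^+)=\Id$, a nonzero $v\in e(E)$ satisfies
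\[
\log\|M_n(\omega^+)v\|=n\chi+o(|n|)\quad(n\to\pm\infty),\qquad\chi=(1-\alpha)\log|\lambda_0|+\alpha\log|\lambda_1| .
\]
If $\operatorname{Im}E>0$, then $\chi\ne0$ by (F2), so $e(E)$ equals $e_+(\omega^+)$ or $e_-(\omega^+)$. These two lines are distinct, so the same alternative holds on the whole upper half of $\Delta$.

Thus one of $m_\pm(\omega^+)$ extends meromorphically to $\Delta$, with real values on the real axis. The corresponding half-line operator then has no essential spectrum in $\Delta$. This contradicts (F2).

\smallskip
\emph{Step 2: $S\equiv\Id$.} Let $d=\operatorname{dist}(E,\conv\Sigma)>0$. We have $|m_\pm|\le1/d$. The difference equation gives $|1/m_\pm|\le|E|+\sup|f|+1/d$. The resolvent identity gives
\[
|m_\pm(T^{\pm n}\omega^+)-m_\pm(T^{\pm n}\omega^-)|\le Ce^{-\kappa n}d^{-2}\qquad(n\ge0).
\]
Hence the products
\[
c_\pm=\prod_{n\ge0}\frac{m_\pm(T^{\pm n}\omega^-)}{m_\pm(T^{\pm n}\omega^+)}
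\]
are holomorphic on $\C\setminus\conv\Sigma$ and tend to $1$ as $E\to\infty$.

Let $E\in\U_0\setminus\conv\Sigma$. By \eqref{e:lines}, $S(m_+(\omega^-),1)^t=c\,(m_+(\omega^+),1)^t$ for some scalar $c$. Apply $M_n(\omega^+)$ to both sides, and use $M_n(\omega^+)S=Q_nM_n(\omega^-)$ together with
\[
M_n(\omega)\binom{m_+(\omega)}{1}=\prod_{j=0}^{n-1}m_+(T^j\omega)\binom{m_+(T^n\omega)}{1}.
\]
Since $Q_n\to\Id$, we obtain $c=c_+$. In the same way, $U(1,m_-(\omega^-))^t=c_-(1,m_-(\omega^+))^t$. By Step 1, $S=U$, and therefore
\[
S=W(\omega^+)\begin{pmatrix}c_+&0\\0&c_-\end{pmatrix}W(\omega^-)^{-1},\qquad W=\begin{pmatrix}m_+&1\\1&m_-\end{pmatrix}.
\]
The left side is holomorphic on $\U_0\supset\conv\Sigma$. The right side is holomorphic on $\C\setminus\conv\Sigma$, since $e_+\neq e_-$ there, and it tends to $\Id$ at infinity. Together they define an entire function, and Liouville's theorem gives $S=U\equiv\Id$.

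By \eqref{e:lines}, $m_\pm(\omega^+)=m_\pm(\omega^-)$. These functions determine the potentials on the two half-lines, so $\delta_n=0$ for all $n$. By Lemma \ref{l:jump}, $f$ is constant. \qed

\subsection{Proof of Theorem \ref{t:A}-(i), (ii) and (iii)}

From now on $f$ and $\kappa$ are those of Lemma \ref{l:code}, and we indicate the dependence on $k$ when needed. Part (i) follows from Theorem \ref{t:B}-(i). Let $\mathcal K_\alpha$ be the set of $k>k_G$ for which $I(k,\cdot)$ has infinitely many zeros in $\Sigma_k$. By Theorem \ref{t:B}, parts (ii) and (iii) reduce to the following lemma.

\begin{lem}\label{l:k}
The set $\mathcal K_\alpha$ is contained in $(k_G,14)$ and has no accumulation point in $(k_G,\infty)$.
\end{lem}

\begin{proof}
Since $\osc f\le k-\nu$, condition \eqref{e:bunch} follows from $(2+k-\nu)^2<\nu$. At $k=14$ we have $\nu>12.5$ and $(2+k-\nu)^2<3.5^2=12.25$. As $k$ grows, $\nu$ increases and $k-\nu$ decreases. So the inequality holds for all $k\ge14$, and Theorem \ref{t:B}-(iii) gives the first claim.

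Next we show that $I$ is jointly analytic. Fix $k_1>k_G$. The linearization of \eqref{e:xi} is invertible on $\ell^\infty(\Z)$, with inverse of norm at most $1/\nu$. By the implicit function theorem, the solution extends holomorphically to complex $k$ near $k_1$, uniformly in $\omega$. For real $k$ near $k_1$, the extension and the solution of Lemma \ref{l:code} both lie in an interval on which $k\cos2\pi x\geq1$. They therefore coincide by \eqref{e:max}.

For complex $k$ close enough to $k_1$, \eqref{e:max} gives $\delta_n=O(e^{-\kappa'|n|})$ uniformly, for any prescribed $\kappa'<\kappa(k_1)$. The bound \eqref{e:growth} also persists. So the series \eqref{e:series} converges uniformly near each point of
\[
\mathcal D=\{(k,E)\in(k_G,\infty)\times\C:\ 2L_k(E)<\kappa(k)\}.
\]
It follows that $I$ is real analytic on this open set.

Let $\mathcal D'$ be the union of the components of $\mathcal D$ on which $I$ vanishes identically. It is open and closed in $\mathcal D$. The compact sets $\{k\}\times\Sigma_k$ lie in $\mathcal D$ and vary continuously in the Hausdorff metric. So the set of $k$ for which $\{k\}\times\Sigma_k$ meets $\mathcal D'$ is open and closed in $(k_G,\infty)$. It does not contain $14$, so it is empty.

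Finally, suppose that distinct $k_j\in\mathcal K_\alpha$ converge to some $k>k_G$. Each $I(k_j,\cdot)$ vanishes identically near some $E_j\in\Sigma_{k_j}$, and we may assume that $E_j\to E\in\Sigma_k$. Choose an interval $J$ and a disc $\Delta$ such that $J\times\Delta\subset\mathcal D$ is a neighborhood of $(k,E)$. Then $I(k_j,\cdot)\equiv0$ on $\Delta$ for large $j$, so $I\equiv0$ on $J\times\Delta$. Thus $(k,E)\in\mathcal D'$, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{t:A}-(iv)}

The reflection symmetry of the chain makes the invariant a perfect square. Write $t=k+2-E$. All $O(\cdot)$ terms below are uniform in $\alpha$ and in complex $|t|\le3$.

\begin{lem}\label{l:phi}
There is a holomorphic function $\varphi$ on $\U$, real for real $E$, such that $I=\varphi^2/4$, and $\Lambda=\Id$ wherever $\varphi=0$. For large $k$, the disc $|t|\le3$ lies in $\U$ and contains $\Sigma$ in its interior. On this disc,
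\[
\varphi=\pm\frac{2\pi^2}{k}\,t+O(k^{-2}),\qquad P=\Id+O(k^{-1}).
\]
\end{lem}

\begin{proof}
We have $\omega^+_n=\omega^-_{-n-1}$. Hence $n\mapsto-\xi(T^{-n}\omega^-)$ solves \eqref{e:xi} for $\omega^+$. By uniqueness,
\[
f(T^n\omega^+)=f(T^{-n}\omega^-)\qquad(n\in\Z).
\]
In particular $\delta_0=0$, and $M(\omega^+)=M(\omega^-)$. Call this matrix $M_*$.

Let $\rho=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, so that $\rho M\rho=M^{-1}$. Then $\Theta=\rho M_*$ is an involution with determinant $-1$ and trace $0$. The symmetry of the potentials gives
\[
M_{-n}(\omega^\mp)=\rho\,M_{n+1}(\omega^\pm)\,\Theta\qquad(n\ge0).
\]
It follows that $G_{-n}=\Theta G_{n+1}^{-1}\Theta$, so $U=\Theta S^{-1}\Theta$ and $\Lambda=(S\Theta)^2$. Put $\varphi=\tr(S\Theta)$. Since $\det(S\Theta)=-1$, Cayley--Hamilton gives
\[
\Lambda=\Id+\varphi\,S\Theta,\qquad\tr\Lambda=2+\varphi^2.
\]
This proves the first assertion.

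Now let $k$ be large. Then $\nu=k+O(1/k)$ and $r=O(1/k)$. So $f-E=t+O(1/k)$, and $\Sigma$ lies in $|t|<3$. On the closed disc we have $\|M\|\le5$, while $e^\kappa>\nu$. Thus the disc lies in $\U$.

The ground states $h^+(n\alpha)$ and $h^-(n\alpha)$ occupy the same well at every site $n\ne0$, and they differ by at most $2$ at $n=0$. By \eqref{e:max}, their difference is at most $2\nu^{-|n|}$. Inside a well, the derivative of $k\cos2\pi x$ is at most $4\pi^2$ in modulus. Hence
\[
|\delta_n|\le8\pi^2\nu^{-|n|}.
\]
By \eqref{e:Q}, $Q_j=\Id+O(\nu^{-|j|})$, and so $P=\Id+O(1/k)$. By \eqref{e:series},
\[
S=\Id+\delta_1M_*^{-1}\Pi M_*+O(k^{-2}).
\]
Since $M_*\Theta=\rho$ and $\tr(M_*^{-1}\Pi\rho)=f(\omega^+)-E$, we obtain $\varphi=\delta_1t+O(k^{-2})$.

It remains to compute $\delta_1$. From \eqref{e:xi}, $\xi_n=(\omega_n-\omega_{n-1})/k+O(k^{-2})$. Therefore
\[
f(T^n\omega)=k+2-\frac{2\pi^2}{k}(\omega_n-\omega_{n-1})^2+O(k^{-2}).
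\]
We have $\omega_1^+=\omega_1^-$ and $\omega_0^+\ne\omega_0^-$. So exactly one of the two numbers $(\omega^\pm_1-\omega^\pm_0)^2$ equals $1$, and the other equals $0$. Thus $\delta_1=\pm2\pi^2/k+O(k^{-2})$.
\end{proof}

By Rouch\'e's theorem, for large $k$ the function $\varphi$ has exactly one zero $E_*$ in the disc $|t|<3$. It is real, because $\varphi$ is real on the real axis, and it satisfies $t=O(1/k)$.

At $E_*$ we have $\Lambda=\Id$, so $A_0$ and $A_1$ commute. Since $P=\Id+O(1/k)$, both have trace $t+O(1/k)=O(1/k)$, so both are elliptic. Commuting elliptic matrices are simultaneously conjugate to rotations. By Proposition \ref{p:red}, all solutions at $E_*$ are bounded. In particular $L(E_*)=0$, and $E_*\in\Sigma$.

At every other point of $\Sigma$ we have $I=\varphi^2/4>0$, so some solution is unbounded by Theorem \ref{t:B}-(i). For noble $\alpha$, Theorem \ref{t:B}-(ii) gives local dimension $D(0)=1$ at $E_*$, and $D(I(E))<1$ at every other $E\in\Sigma$. \qed

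\appendix

\section{Background results}\label{app}

The following facts are known. In (F1)--(F4), $\Omega$ is minimal and uniquely ergodic, and $f$ is real and continuous.

\begin{enumerate}[(F1)]
\item (Furman \cite{Fur}.) For every $E\in\C$,
\[
\limsup_{n\to\infty}\sup_{\omega\in\Omega}\tfrac1n\log\|M_n(\omega)\|\le L(E).
\]

\item (Johnson's theorem and standard consequences of minimality; see \cite{DF}.) If $E\notin\Sigma$, the cocycle is uniformly hyperbolic. In that case $L(E)>0$, there are solutions decaying exponentially at $+\infty$ and at $-\infty$, and every nonzero solution grows exponentially in at least one direction. If $E\in\Sigma$, then for some $\omega$ there is a nonzero real solution that is bounded on $\Z$. Every half-line restriction of every $H_\omega$ has essential spectrum $\Sigma$.

\item (Kotani theory \cite{Sim,Kot}.) Each $H_\omega$ is reflectionless on $\{E\in\R:L(E)=0\}$. That is, for almost every $E$ in this set,
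\[
\operatorname{Im}m_+(\omega,E+i0)>0,\qquad m_+(\omega,E+i0)\,\overline{m_-(\omega,E+i0)}=1.
\]
This is first obtained for $\mu$-almost every $\omega$. It extends to every $\omega$ because the property is preserved under pointwise limits of uniformly bounded potentials \cite{Kot,Rem}.

\item (See \cite{Yoc}.) Let $E$ be real. If $\sup_{n\ge0}\|M_n(\omega)\|<\infty$ for one $\omega$, then $M$ is conjugate, by a continuous map $\Omega\to\mathrm{SL}(2,\R)$, to a cocycle of rotations.

\item (Sturmian combinatorics \cite{DL1,DKL}.) For each $n\geq1$, every $\omega\in\Omega$ has a partition into \emph{long} blocks $s_n$ and \emph{short} blocks $s_{n-1}$, with no two short blocks adjacent. The partition of level $n$ arises from that of level $n+1$ by splitting each block $s_{n+1}$ as $s_n^{a_{n+1}}s_{n-1}$. The word $s_n$ is a prefix of $s_{n+1}$, and the words $s_ns_{n+1}$ and $s_{n+1}s_n$ differ only in their last two letters.
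\end{enumerate}

\end{document}
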